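\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CK}{CK}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\G}{K_0'}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\para}[1]{\medskip\noindent\emph{#1}.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

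\begin{document}
\begin{abstract}
We determine the denominators of the homological Chern character of possibly singular varieties in characteristic $p$, in terms of the degree of imperfection of the base field. When this degree is finite, the exponent of $p$ in a component of given dimension grows logarithmically with the codimension, whereas the bound conjectured by Haution is linear. In this case we also lift the optimal multiples of the Chern character to Chow groups with $\Zz_{(p)}$-coefficients, torsion included.
\end{abstract}

\title[Optimal denominators of the Chern character]{Optimal denominators of the Chern character in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $X$ be a possibly singular variety over a field $k$. The Riemann--Roch theorem of Baum, Fulton and MacPherson \cite{BFM} attaches to an element $x$ of the Grothendieck group $\G(X)$ of coherent sheaves a family of rational cycle classes
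\[
\ch_i(x)\in \CH_i(X)_\Qq .
\]
This paper is about their denominators. Guided by a theorem of Adams in topology \cite{Ada}, Haution proposed in \cite{Hau} the following bound, for each prime $p$.

\begin{conjecture}
If $x$ is supported in dimension $\leq i+n$, then $p^{[n/(p-1)]}\cdot\ch_i(x)$ comes from $\CH_i(X)\otimes\Zz_{(p)}$.
\end{conjecture}

He proved it when the characteristic of $k$ is not $p$, and, in characteristic $p$, when $n<p(p-1)$ \cite[Theorems 4.2 and 3.2]{Hau}. His motivation was the construction of Steenrod operations at the characteristic. These have since been obtained by homotopical methods by Primozic \cite{Pri} and Annala--Elmanto \cite{AE}, and Bachmann--Hopkins \cite{BH} have determined the motivic Steenrod algebra and proved the Hopkins--Morel isomorphism in characteristic $p$. In another direction, Rost \cite{Ros} used the Frobenius morphism to show that Euler characteristics satisfy additional divisibility properties over a perfect field (see \cite[\S9]{Hau}).

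We prove the conjecture for all $n$, and we show that in characteristic $p$ the true exponent is usually much smaller. For $r,n\in\Nn$ put
\[
\lambda(r,n)=\max\Big\{a_1+\dots+a_r \;:\; a_j\in\Nn,\ \sum_{j=1}^r(p^{a_j}-1)\leq n\Big\},
\]
and put $\lambda(\infty,n)=\max_r\lambda(r,n)=[n/(p-1)]$.

\begin{maintheorem}
Let $k$ be a field of characteristic $p$ with $[k:k^p]=p^e$, where $0\leq e\leq\infty$. Let $X$ be a variety over $k$, and let $x\in\G(X)$ be supported in dimension $\leq i+n$. Then
\[
p^{\lambda(i+e,n)}\cdot\ch_i(x)\quad\text{comes from}\quad \CH_i(X)\otimes\Zz_{(p)}.
\]
The exponent is optimal for all $i$ and $n$ over every perfect field, and over a suitable field for each value of $e$.
\end{maintheorem}

These are Theorems \ref{th:main} and \ref{th:sharp}. We have $\lambda(0,n)=0$, which is the case related to Rost's work, and $\lambda(r,n)\leq r\log_p(1+n/r)$ for $0<r<\infty$. For instance, on varieties of dimension $d$ over a perfect field, the exact exponent for $\ch_1$ is $[\log_p d]$, in place of the conjectured $[(d-1)/(p-1)]$.

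The outline of the proof comes from \cite{Ati} and \cite{Hau}: one compares the topological filtration with an operator of which $\ch_i$ is an eigenvector. Our operator is the Frobenius push-forward $F_*$, whose use is standard in local algebra \cite{Rob}. The new ingredient is a divisibility property of $F_*$ with respect to the filtration (Corollary \ref{cor:frob}), a homological counterpart of Atiyah's decomposition of the Adams operation $\psi^p$. To prove it, we compare a purely inseparable cover with the cover generated by a few generic functions, and bound the discrepancy by counting jets of order $p-1$. Neither resolution of singularities nor motivic homotopy theory is used.

In Part 2 we assume that $e$ is finite, and take torsion into account. We construct natural transformations
\[
\CK_{i+n}(X)\to\CH_i(X)\otimes\Zz_{(p)}
\]
on connective $K$-theory which lift $p^{\lambda(i+e,n)}\cdot\ch_i$ (Theorem \ref{th:lift}). For smooth varieties in characteristic zero, a Riemann--Roch theorem retaining torsion, with the classical denominators, is due to Pappas \cite{Pap}.

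Part 3 contains two consequences. The $p$-primary part of the kernel of $\CH_i(X)\to\gr_i\G(X)$ is killed by an integer which, for fixed $i$ and $e$, is bounded by a polynomial in $\dim X$. Moreover, the homological Steenrod operations of \cite{Hau} satisfy an instability condition.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notations}
\para{Varieties} Throughout, $k$ is a field of characteristic $p>0$, and $e\in\Nn\cup\{\infty\}$ is its degree of imperfection, so that $[k:k^p]=p^e$. By a variety we mean a quasi-projective $k$-scheme, not necessarily reduced. The dimension $\dim\xi$ of a point $\xi$ is that of its closure.

\para{Valuations} For an abelian group $A$ and $a\in A_\Qq$, we write $v_p(a)\geq b$ when $p^{-b}a$ lies in the image of $A\otimes\Zz_{(p)}$.

\para{Topological filtration} The sheaves supported in dimension $\leq m$ generate a subgroup $\G(X)_{(m)}$ of $\G(X)$. We write $\gr_m\G(X)$ for its quotient by $\G(X)_{(m-1)}$. When $\dim X\leq s$, the group $\gr_s\G(X)$ is the free abelian group of $s$-cycles.

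\para{Torsors} A \emph{torsor} of rank $n$ will be a torsor $X'\to X$ under a vector bundle of rank $n$. Every variety admits a torsor with $X'$ affine \cite[Lemme 1.5]{Jou}. The pull-back $\G(X)\to\G(X')$ is bijective \cite[\S7, Proposition 4.1]{Qui}, and the pull-back on Chow groups is surjective \cite[Proposition 1.9]{Ful}. Therefore
\begin{equation}\label{eq:homotopy}
\G(X)_{(m)}\xrightarrow{\ \sim\ }\G(X')_{(m+n)}\quad\text{for all }m\in\Zz.
\end{equation}

\para{Chern character} We write $\ch=\sum_i\ch_i$ for the transformation $\tau$ of \cite[Theorem 18.3]{Ful}. It commutes with projective push-forwards, and with extension of the base field \cite[Theorem 3.1]{Hau2}. If $X$ is integral of dimension $i$, then $\ch_i[\Oc_X]=[X]$. If $X$ is a local complete intersection, then $\ch[\Oc_X]$ is the Todd class of the virtual tangent bundle.

\part{Denominators of the Chern character}

\section{Covers of height one}
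A \emph{cover} will be a finite surjective morphism of varieties $\pi\colon Y\to X$ such that the $p$-th power of each local section of $\pi_*\Oc_Y$ lies in the image of $\Oc_X$. Covers are homeomorphisms, and are stable under base change. In particular $\pi_*$ is injective on cycles. For $\eta\in Y$ with image $\xi\in X$ we have $k(\eta)^p\subset k(\xi)$, so that
\[
[k(\eta):k(\xi)]=p^{\delta(\eta)},\quad\text{where }\delta(\eta)=\dim_{k(\eta)}\Omega_{k(\eta)/k(\xi)}.
\]
We define the \emph{weight} of $\eta$ as
\[
\wt(\eta)=p\cdot\dim\eta-(p-1)\cdot\delta(\eta),
\]
and say that $\pi$ has weight $\leq w$ if all points of $Y$ do. This condition passes to the restriction of $\pi$ over a closed subscheme of $X$, and to any cover of $X$ admitting an $X$-morphism to $Y$. A pair of integers $(m,c)$ will be called \emph{$w$-admissible} if
\[
c\geq0\quad\text{and}\quad pm-(p-1)c\leq w.
\]

\begin{lemma}\label{lem:weight}
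Let $\pi\colon Y\to X$ be a cover of weight $\leq w$.
\begin{enumerate}[(i)]
\item Its base change along a smooth morphism $X'\to X$ of relative dimension $n$ has weight $\leq w+pn$.
\item If $\pi'$ is a cover of $\Fp$-varieties of weight $\leq w'$, then $\pi\times_{\Fp}\pi'$ has weight $\leq w+w'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\eta\in Y$ have image $\xi$. The fibre $T=X'\times_X\Spec k(\eta)$ is regular, and its module of differentials over $X'\times_X\Spec k(\xi)$ is free of rank $\delta(\eta)$. If $\zeta\in T$ has codimension $j$, then $\mathfrak m_\zeta/\mathfrak m_\zeta^2$ has dimension $j$, and the conormal sequence gives
\begin{equation}\label{eq:conormal}
\delta(\zeta)\geq\delta(\eta)-j.
\end{equation}
As $\dim\zeta=\dim\eta+n-j$, we obtain $\wt(\zeta)\leq\wt(\eta)+pn-j$.

(ii) Argue in the same way with the regular scheme $T=\Spec(k(\eta)\otimes_{\Fp}\Fp(\eta'))$. A point $\zeta\in T$ of codimension $j$ satisfies $\dim\zeta=\dim\eta+\dim\eta'-j$ and $\delta(\zeta)\geq\delta(\eta)+\delta(\eta')-j$.
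\end{proof}

To $g=(g_1,\dots,g_c)\in\Oc(X)^c$ we attach the \emph{standard cover of length $c$}
\[
\kappa\colon X_g=\Spec_X\Oc_X[t_1,\dots,t_c]/(t_1^p-g_1,\dots,t_c^p-g_c)\to X.
\]
Since $\kappa_*\Oc_{X_g}$ is free, we have $\kappa_*\kappa^*=p^c$. An $X$-morphism $\rho\colon Y\to X_g$ amounts to functions $f_l$ on $Y$ with $f_l^p=\pi^*g_l$. The residue field of $\rho(\eta)$ is then the subfield of $k(\eta)$ generated over $k(\xi)$ by the values of the $f_l$.

Assume that $X$ is affine. Choose generators $a_1,\dots,a_q$ of the $\Oc(X)$-module $\Oc(Y)$, and $a'_\mu\in\Oc(X)$ with $\pi^*a'_\mu=a_\mu^p$. Given $c\geq0$, let $N=cq$ and $V=X\times\Aa^N$, with coordinates $u_{l\mu}$. The functions
\begin{equation}\label{eq:universal}
f_l=\sum_\mu u_{l\mu}a_\mu,\qquad g_l=\sum_\mu u_{l\mu}^pa'_\mu\qquad(1\leq l\leq c)
\end{equation}
define a morphism $\rho\colon Y\times\Aa^N\to V_g$ of covers of $V$. The rest of the paper depends on the following estimate.

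\begin{proposition}\label{prop:key}
If $\pi$ has weight $\leq w$ and $(\dim X,c)$ is $w$-admissible, then $V_g\to V$ has weight $\leq w+pN$.
\end{proposition}
\begin{proof}
Let $\zeta$ be a point of $Y\times\Aa^N$, with images $\eta\in Y$, $\xi\in X$ and $\omega\in V$. Put $K=k(\xi)$ and $L=k(\eta)$, and let $j$ be the codimension of $\zeta$ in $\Aa^N_L$. The residue field of $\rho(\zeta)$ is $M=k(\omega)(f_1,\dots,f_c)\subset k(\zeta)$. Write $[k(\zeta):M]=p^b$. If $b=0$, then $\wt(\rho(\zeta))=\wt(\zeta)$ and Lemma \ref{lem:weight} applies. Assume that $b>0$. We claim that
\begin{equation}\label{eq:jets}
j\geq(p-1)(c-\delta(\eta)+b).
\end{equation}
By \eqref{eq:conormal} we have $\delta(\rho(\zeta))\geq\delta(\eta)-j-b$. So the claim implies $(p-1)(c-\delta(\rho(\zeta)))\leq pj$, and then
\[
\wt(\rho(\zeta))=p(\dim\eta+N-j)-(p-1)\delta(\rho(\zeta))\leq p(\dim\eta+N)-(p-1)c\leq w+pN.
\]

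We now prove \eqref{eq:jets}. Let $E/D$ be a field extension of degree $p^a$ with $E^p\subset D$. Let $J(E/D)$ be the functor sending an $E$-algebra $R$ to the set of surjective $R$-algebra morphisms
\[
\gamma\colon R\otimes_DE\to R[t]/t^p
\]
whose reduction modulo $t$ is the multiplication map. A $p$-basis of $E/D$ identifies $R\otimes_DE$ with the augmented algebra $R[\epsilon_1,\dots,\epsilon_a]/(\epsilon_1^p,\dots,\epsilon_a^p)$, and every element of $tR[t]/t^p$ has zero $p$-th power. Thus $J(E/D)$ is an open subscheme of $\Aa_E^{(p-1)a}$, which is non-empty if $a>0$.

Let $I\subset J(L/K)\times_L\Aa^N_L$ be the scheme of pairs $(\gamma,u)$ such that
\[
\gamma\Big(\sum_\mu u_{l\mu}\otimes a_\mu\Big)\in R\subset R[t]/t^p\qquad\text{for }l=1,\dots,c.
\]
The $a_\mu$ span $L$ over $K$ and $\gamma$ is surjective, so these are $(p-1)c$ independent linear conditions on $u$. Hence the dimension of $I$ as an $L$-scheme satisfies
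\[
\dim I\leq N+(p-1)(\delta(\eta)-c).
\]
On the other hand $k(\zeta)=k(\omega)L$. Therefore $R\otimes_KL\to R\otimes_Mk(\zeta)$ is surjective for every $k(\zeta)$-algebra $R$, which yields a monomorphism $J(k(\zeta)/M)\to J(L/K)_{k(\zeta)}$. The values of $u_{l\mu}$ and of $f_l$ at $\zeta$ lie in $M$, so this surjection sends $\sum_\mu u_{l\mu}\otimes a_\mu$ to $1\otimes f_l=f_l\otimes1$. It follows that the monomorphism lands in the fibre of $I\to\Aa^N_L$ over $\zeta$. Thus
\[
\dim I\geq(N-j)+(p-1)b.
\]
Comparing the two estimates gives \eqref{eq:jets}.
\end{proof}

\section{Integrality in every codimension}

\begin{theorem}\label{th:push}
Let $\pi\colon Y\to X$ be a cover of weight $\leq w$, with $\dim X\leq s$. Then
\[
\pi_*\G(Y)\subset\sum p^c\cdot\G(X)_{(m)},
\]
where $(m,c)$ runs over the $w$-admissible pairs with $m\leq s$.
\end{theorem}
\begin{proof}
We use induction on $ps-w$. If $ps\leq w$, then $(s,0)$ is admissible and there is nothing to prove. In general, let $c$ be minimal such that $(s,c)$ is $w$-admissible.

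By \eqref{eq:homotopy} and Lemma \ref{lem:weight}, we may replace $X$ by a torsor of rank $n$ and $(s,w)$ by $(s+n,w+pn)$. This changes neither $ps-w$ nor $c$. We may thus assume that $X$ is affine, and then, by Proposition \ref{prop:key}, that there is an $X$-morphism $\rho\colon Y\to X_g$ to a standard cover $\kappa$ of length $c$ and weight $\leq w$.

Let $y\in\G(Y)$. Each point $\eta\in Y$ of dimension $s$ has $\delta(\eta)\geq c$. Hence there is $x\in\G(X)$ with $\pi_*y\equiv p^cx$ modulo $\G(X)_{(s-1)}$. Put $z=\rho_*y-\kappa^*x$, so that
\[
\pi_*y=p^cx+\kappa_*z.
\]
As $\kappa_*$ is injective on $s$-cycles, $z$ lies in $\G(X_g)_{(s-1)}$. It therefore comes from $\G(\kappa^{-1}Z)$, for a closed subscheme $Z\subset X$ of dimension $\leq s-1$. The induction hypothesis applies to $\kappa^{-1}Z\to Z$.
\end{proof}

Assume that $e<\infty$. The absolute Frobenius $F\colon X\to X$ is then finite. It is a cover, provided that its source is given the $k$-structure for which $F$ is a $k$-morphism. This change of structure affects neither $\G$, nor $\CH$, nor the dimensions of points. For this cover $\delta(\eta)=\dim\eta+e$. Thus, when $\dim X\leq d$, it has weight at most
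\[
w_d=d-(p-1)e.
\]

\begin{corollary}\label{cor:frob}
Assume that $e<\infty$, and let $x\in\G(X)_{(d)}$. Then
\[
F_*x-p^{d+e}x\in\sum p^c\cdot\G(X)_{(m)},
\]
where the sum is over $m<d$ and $c\geq0$ such that $p(m+e)-(p-1)c\leq d+e$.
\end{corollary}
\begin{proof}
We may assume that $\dim X\leq d$. The inequality says that $(m,c)$ is $w_d$-admissible, and for $m=d$ it reads $c\geq d+e$. By Theorem \ref{th:push}, the element $F_*x-p^{d+e}x'$ lies in the displayed sum for some $x'\in\G(X)$. Since $F_*$ multiplies $d$-cycles by $p^{d+e}$, we have $x'-x\in\G(X)_{(d-1)}$. The pair $(d-1,d+e)$ occurs in the sum, so we may replace $x'$ by $x$.
\end{proof}

\begin{theorem}\label{th:main}
Let $i,n\geq0$, let $X$ be a variety, and let $x\in\G(X)_{(i+n)}$. Then
\[
v_p(\ch_i(x))\geq-\lambda(i+e,n).
\]
\end{theorem}
\begin{proof}
Assume first that $e<\infty$, and put $r=i+e$. The case $n=0$ is clear, and we use induction on $n$. Apply $\ch_i$ to Corollary \ref{cor:frob}, with $d=i+n$. By Lemma \ref{lem:eigen} below, the element
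\[
p^r(1-p^n)\cdot\ch_i(x)
\]
is a sum of terms $p^c\ch_i(x')$ with $x'\in\G(X)_{(i+n')}$, $n'<n$ and $p(n'+r)-(p-1)c\leq n+r$. The terms with $n'<0$ vanish. For the others, the induction hypothesis and Lemma \ref{lem:lambda} below give
\[
v_p(p^c\ch_i(x'))\geq c-\lambda(r,n')\geq r-\lambda(r,n).
\]
Since $1-p^n$ is a unit of $\Zz_{(p)}$, the bound follows.

Now let $e=\infty$. The variety $X$ and the class $x\in\G(X)_{(i+n)}$ come from a finitely generated subfield of $k$, whose degree of imperfection $e_0$ is finite. We conclude by extending scalars, because $\lambda(i+e_0,n)\leq\lambda(\infty,n)$.
\end{proof}

\begin{lemma}\label{lem:eigen}
If $e<\infty$, then $\ch_i\circ F_*=p^{i+e}\cdot\ch_i$.
\end{lemma}
\begin{proof}
The map $F_*$ multiplies $i$-cycles by $p^{i+e}$. It thus suffices to see that the two $k$-structures on $X$ give the same Chern character. By \cite[Theorem 4.1]{dJ}, the space $\G(X)_\Qq$ is spanned by projective push-forwards of classes $[\Oc_Z]$ with $Z$ regular. Such a $Z$ is a local complete intersection for both structures. The two virtual tangent bundles differ by the pull-back of the virtual tangent bundle of $F\colon\Spec k\to\Spec k$. The latter has rank zero, hence vanishes in $K_0(k)$.
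\end{proof}

\begin{lemma}\label{lem:lambda}
Let $r,c\in\Nn$ and $0\leq n'\leq n$ be such that $p(n'+r)-(p-1)c\leq n+r$. Then
\[
\lambda(r,n)\geq\lambda(r,n')+r-c.
\]
\end{lemma}
\begin{proof}
This is clear if $c\geq r$. Otherwise, choose $a_1,\dots,a_r$ with sum $\lambda(r,n')$ and $\sum_jp^{a_j}\leq n'+r$. Add $1$ to each $a_j$ with $j>c$. The new sum of powers is
\[
p\sum_{j=1}^rp^{a_j}-(p-1)\sum_{j=1}^cp^{a_j}\leq p(n'+r)-(p-1)c\leq n+r.\qedhere
\]
\end{proof}

\section{Optimality}
Let $k_0$ be the perfect closure of $\overline{\mathbb F}_p(s_1,s_2,\dots)$. The field $k_e=k_0(t_1,\dots,t_e)$ has degree of imperfection $e$; when $e=\infty$ we use countably many variables.

\begin{theorem}\label{th:sharp}
Assume that $k$ is perfect, or that $k=k_e$. For all $i,n\geq0$ there is a smooth projective variety $X$ of dimension $i+n$ such that
\[
v_p(\ch_i[\Oc_X])=-\lambda(i+e,n).
\]
\end{theorem}
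\begin{proof}
Let $S$ be a product of Severi--Brauer varieties, and consider
\[
X=\Pp^{q_1}\times\dots\times\Pp^{q_i}\times S\times\Pp^m.
\]
Let $h_1,\dots,h_i$ be the hyperplane classes of the first $i$ factors. As $\chi(\Oc_S)=1$, we have for all integers $u_1,\dots,u_i$
\[
\deg\Big(\exp\Big(\sum_ju_jh_j\Big)\cdot\ch[\Oc_X]\Big)=\chi(X,\Oc(u_1,\dots,u_i))=\prod_{j=1}^i\prod_{\nu=1}^{q_j}\Big(1+\frac{u_j}\nu\Big).
\]
The coefficient of $u_1\cdots u_i$ gives
\begin{equation}\label{eq:harmonic}
\deg(h_1\cdots h_i\cdot\ch_i[\Oc_X])=\prod_{j=1}^i\Big(1+\frac12+\dots+\frac1{q_j}\Big).
\end{equation}

Choose a finite $e'\leq e$ and integers $a_1,\dots,a_i,b_1,\dots,b_{e'}$ realising the maximum $\lambda(i+e,n)$. Take $q_j=p^{a_j}$, so that \eqref{eq:harmonic} has $p$-adic valuation $-\sum a_j$. If $k$ is perfect, take $S=\Spec k$.

If $k=k_e$, choose by Artin--Schreier--Witt theory a cyclic extension of $\overline{\mathbb F}_p(s_j)$ of degree $p^{b_j}$, for each $j\leq e'$. These induce linearly disjoint cyclic extensions $L_j/k_0$ of the same degrees. Let $A_j$ be the cyclic $k$-algebra defined by $L_j$ and $t_j$. The tensor product of the $A_j$ is a central localisation of a twisted polynomial ring over the field $\bigotimes_jL_j$. It has no zero divisors, hence is a division algebra. Let $S$ be the product of the Severi--Brauer varieties of the $A_j$. The residue field of a closed point of $X$ splits this division algebra, so its degree is divisible by $p^{\sum b_j}$.

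In both cases $\dim X=i+\sum(p^{a_j}-1)+\sum(p^{b_j}-1)+m$, which equals $i+n$ for some $m\geq0$. If $v_p(\ch_i[\Oc_X])\geq-b$, then \eqref{eq:harmonic} shows that $-\sum a_j\geq-b+\sum b_j$, that is, $b\geq\lambda(i+e,n)$. Together with Theorem \ref{th:main}, this proves the statement.
\end{proof}

Taking all primes into account, we obtain the exact denominator.

\begin{corollary}
Fix $p,e,i,n$. The least positive integer $D$ such that $D\cdot\ch_i(x)$ comes from $\CH_i(X)$, for all varieties $X$ over fields of characteristic $p$ and degree of imperfection $e$ and all $x\in\G(X)_{(i+n)}$, is
\[
D=p^{\lambda(i+e,n)}\cdot\prod_{\ell\neq p\ \mathrm{prime}}\ell^{[n/(\ell-1)]}.
\]
\end{corollary}
\begin{proof}
This integer has the required property by Theorem \ref{th:main} and \cite[Theorem 4.2]{Hau}. Its $p$-part is minimal by Theorem \ref{th:sharp}. Let $\ell\neq p$. The tensor product of the symbol algebras $(s_{2j-1},s_{2j})_\ell$, for $j\leq[n/(\ell-1)]$, is a division algebra over $\overline{\mathbb F}_p(s_1,s_2,\dots)$ by the argument above. It remains so after purely inseparable and purely transcendental extensions, hence over $k_e$. Now use \eqref{eq:harmonic} with all $q_j=1$ and the Severi--Brauer varieties of these algebras.
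\end{proof}

\begin{remark}
We do not claim that the bound is attained over every imperfect field. Also, the improvement on the conjectured exponent does not extend to the Chern character relative to a regular base, considered in \cite[Appendix A]{Hau}. Indeed, take for base the total space of $\Oc(1)$ over $\Pp^n_{\Fp}$. The last component of the Chern character of the zero section has degree $\pm1/(n+1)!$, whose valuation is $-n/(p-1)$ when $n+1$ is a power of $p$.
\end{remark}

\part{Operations with values in Chow groups}
The proof of Theorem \ref{th:main} divides by $p^r$, and so loses the torsion. In order to keep it, we show that the decomposition of Theorem \ref{th:push} is canonical when viewed in a suitable group.

\section{Connective $K$-theory}
Let $B_m(X)$ be the colimit of the groups $\G(Z)$ over the closed subschemes $Z\subset X$ of dimension $\leq m$. The connective $K$-group $\CK_m(X)$ is the image of $B_m(X)\to B_{m+1}(X)$. We use the following facts from \cite{Cai} and \cite[\S3]{HM}. These groups have projective push-forwards, flat pull-backs and external products. The natural map $\beta\colon\CK_{m-1}(X)\to\CK_m(X)$ has cokernel $\CH_m(X)$. On $\CK$, the pull-back along a torsor is bijective. The group $\CK_m(X\times\Pp^N)$ is generated by the classes $x\times[\Oc_{\Pp^j}]$ with $x\in\CK_{m-j}(X)$. Note also that if $\dim X\leq s$, then $\CK_s(X)=\G(X)$, and $\beta$ identifies $\CK_{s-1}(X)$ with $\G(X)_{(s-1)}$.

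\para{Specialisation} Let $h\in\Oc(X)$ have zero scheme $X_0$. There is a morphism
\[
h^!\colon B_m(X)\to B_{m-1}(X_0)
\]
which sends $[M]$ to $[M/hM]$ if $h$ is injective on $M$, and to $0$ if $h$ is nilpotent on $M$. To construct it, first restrict to $X-X_0$. For a closed subscheme $Z\subset X-X_0$ with closure $\overline Z$, the map $\G(\overline Z)\to\G(\overline Z\cap X_0)$ given by $[M]\mapsto[\coker h]-[\ker h]$ then factors through $\G(Z)$, by localisation. The morphism $h^!$ commutes with finite push-forwards, flat pull-backs and the maps $B_m\to B_{m+1}$. In particular it descends to $\CK$.

On $X\times\Aa^1$ we write $i_a^!$ for $(t-a)^!$, where $a\in\{0,1\}$. The maps $i_0^!$ and $i_1^!$ agree on $\CK$, since both are inverse to the pull-back. Moreover
\begin{equation}\label{eq:kernel}
\ker\big(B_m(X)\to\CK_m(X)\big)=(i_0^!-i_1^!)\,B_{m+1}(X\times\Aa^1).
\end{equation}
Indeed this kernel is generated by the differences of the fibres over $0$ and $\infty$ of graphs of non-constant rational functions on $(m+1)$-dimensional subvarieties \cite[\S3.3]{HM}, and one may remove the point $1$ from $\Pp^1$.

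\para{The groups $R_{s,w}$} Let $R_{s,w}(X)$ be the abelian group generated by symbols $\sigma^cx$, additive in $x\in\CK_m(X)$, where $(m,c)$ is $w$-admissible and $m\leq s$. We impose the relations
\[
\sigma^{c+1}x=p\cdot\sigma^cx\qquad\text{and}\qquad\sigma^c(\beta x)=\sigma^cx
\]
whenever both sides are defined. Thus $\sigma$ stands for a factor $p$ which has not yet been multiplied out. Doing so gives a morphism
\[
\varepsilon\colon R_{s,w}(X)\to\CK_s(X),\qquad\sigma^cx\mapsto p^c\beta^{s-m}x,
\]
which is bijective if $ps\leq w$. The natural maps $R_{s,w}\to R_{s',w'}$, for $s\leq s'$ and $w\leq w'$, will be omitted from the notation.

The groups $R_{s,w}$ inherit the operations of $\CK$. Push-forwards preserve $(s,w)$, and external products add the indices. A flat pull-back of relative dimension $n$ changes $(s,w)$ to $(s+n,w+pn)$, and $h^!$ changes it to $(s-1,w-p)$. Again, the pull-back along a torsor is bijective, and $i_0^!=i_1^!$.

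\begin{lemma}\label{lem:R}
If $\dim X\leq s$, then $R_{s-1,w}(X)\to R_{s,w}(X)$ is injective, with image $\varepsilon^{-1}(\G(X)_{(s-1)})$.
\end{lemma}
\begin{proof}
Let $c$ be minimal such that $(s,c)$ is $w$-admissible. By definition, $R_{s,w}(X)$ is the pushout of
\[
\CK_s(X)\xleftarrow{\ \beta\ }\CK_{s-1}(X)\xrightarrow{\ \sigma^c\ }R_{s-1,w}(X).
\]
Here $\beta$ is injective, and its cokernel is the group of $s$-cycles. The same is then true of $R_{s-1,w}(X)\to R_{s,w}(X)$. On these cokernels $\varepsilon$ induces multiplication by $p^c$, which is injective.
\end{proof}

\section{Divided push-forwards}

\begin{proposition}\label{prop:divided}
One can attach to all $s,w\in\Zz$ and all covers $\pi\colon Y\to X$ of weight $\leq w$ morphisms
\[
\pi_!\colon\CK_s(Y)\to R_{s,w}(X)
\]
with the following properties.
\begin{enumerate}[(a)]
\item We have $\varepsilon\circ\pi_!=\pi_*$ and $\pi_!\circ\beta=\pi_!$.
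\item If $\rho\colon Y'\to Y$ is a morphism of covers of $X$, then $(\pi\circ\rho)_!=\pi_!\circ\rho_*$.
\item They commute with push-forward along closed embeddings $Z\to X$, and with pull-back along smooth morphisms $X'\to X$ of constant relative dimension. Here $Z$ and $X'$ carry the base change of $\pi$.
\item Let $h\in\Oc(X)$. If the restriction $\pi_0$ of $\pi$ over the zero scheme $X_0$ of $h$ has weight $\leq w-p$, then $h^!\circ\pi_!=\pi_{0!}\circ h^!$.
\item If $\kappa\colon X_g\to X$ is a standard cover of length $c$ and weight $\leq w$, and $(s,c)$ is $w$-admissible, then $\kappa_!\kappa^*x=\sigma^cx$ for $x\in\CK_s(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Until the last step, all varieties are affine. We construct the morphisms and prove their properties simultaneously, in the manner of Vishik's construction of operations \cite{Vis}. The induction is on $ps-w$, an integer which the operations in (c) and (d) preserve. If $ps\leq w$, we take $\pi_!=\varepsilon^{-1}\circ\pi_*$, and all properties are clear. Assume now that $ps>w$, and let $c_0$ be minimal such that $(s,c_0)$ is $w$-admissible.

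\emph{Step 1: charts.} Assume that $\dim X\leq s$, and let $y\in\G(Y)$. A \emph{chart} for $y$ is an $X$-morphism $\rho\colon Y\to X_g$ to a standard cover $\kappa$ of weight $\leq w$, whose length $c$ satisfies two conditions: $c\geq c_0$, and there is $x\in\G(X)$ with $\pi_*y\equiv p^cx$ modulo $\G(X)_{(s-1)}$. As in the proof of Theorem \ref{th:push}, the second condition is automatic if $c=c_0$, and
\begin{equation}\label{eq:chart}
\rho_*y=\kappa^*x+\beta z
\end{equation}
for a unique $z\in\CK_{s-1}(X_g)$. The \emph{value} of the chart is
\[
\sigma^cx+\kappa_!z\in R_{s,w}(X),
\]
where $\kappa_!z$ is defined by induction. Two choices of $x$ differ by an element of $\CK_{s-1}(X)$, so the value does not depend on $x$, by (e) for $(s-1,w)$. By Lemma \ref{lem:weight} and the inductive case of (c), charts and their values are compatible with smooth pull-backs. We identify $R_{s,w}(X)$ with $R_{s+n,w+pn}(X\times\Aa^n)$.

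If $c$ satisfies the two conditions, then \eqref{eq:universal} defines a chart for $y\times\Aa^N$ over $V=X\times\Aa^N$, by Proposition \ref{prop:key}. We call it the \emph{universal chart} of length $c$, and write $f^u,g^u$ for its functions.

\emph{Step 2: all charts for $y$ have the same value.} Consider a chart of length $c$, given by functions $f,g$. Over $V\times\Aa^1$ put
\[
f^t=(1-t)f+tf^u,\qquad g^t=(1-t)^pg+t^pg^u.
\]
Over $t=0$ this is the pull-back of the given chart to $V$, and over $t=1$ it is the universal chart. Both have weight $\leq w+pN$. Write $f_l=\sum_\mu b_{l\mu}a_\mu$ with $b_{l\mu}\in\Oc(X)$. Over $t\neq0$, the functions $f^t$ are the pull-backs of $f^u$ along the smooth $X$-morphism
\[
V\times\mathbb G_m\to V,\qquad(u,t)\mapsto(1-t)b+tu.
\]
These functions determine the residue fields of the standard cover defined by $g^t$. By Lemma \ref{lem:weight}, this cover therefore has weight $\leq w+pN+p$ on the whole of $V\times\Aa^1$, and we have a chart for $y\times\Aa^{N+1}$. Apply $i_a^!$ to its relation \eqref{eq:chart}. By the inductive case of (d), the map $i_a^!$ sends the value of this chart to the value of its restriction over $t=a$. Since $i_0^!=i_1^!$, the given chart has the same value as the universal chart of length $c$.

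Next, forget the last $c-c_0$ functions in this universal chart. We obtain a morphism of standard covers from $\kappa$ to a cover $\kappa'$, which is pulled back from the universal chart of length $c_0$. The push-forward sends $\kappa^*x$ to $\kappa'^*(p^{c-c_0}x)$. By the inductive case of (b), the universal charts of lengths $c$ and $c_0$ have the same value.

\emph{Step 3: definition on $B_s(Y)$.} When $\dim X\leq s$, let $\pi_!y$ be the value of any chart for $y\times\Aa^n$, for any $n$. This is well defined by Step 2, applied over $X\times\Aa^n$. It is additive, because the universal chart of length $c_0$ serves for all $y$.

Applying $\kappa_*$ to \eqref{eq:chart} gives $\varepsilon\pi_!y=\pi_*y$. If $y=\beta y'$, we may take $x=0$ and $z=\rho_*y'$, so that $\pi_!y=\kappa_!\rho_*y'=\pi_!y'$. This proves (a). In (b), a chart for $\rho_*y'$ gives by composition a chart for $y'$ with the same value. For (e), use the identity of $X_g$ as a chart. For a closed embedding $Z\to X$, restrict the universal chart of length $c_0$ over $Z$, push \eqref{eq:chart} forward, and use the inductive case of (c). Smooth pull-backs were treated in Step 1.

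Passing to the colimit over the closed subschemes of dimension $\leq s$, we obtain for every affine $X$ a morphism $\pi_!\colon B_s(Y)\to R_{s,w}(X)$ satisfying (a), (b), (c) and (e).

\emph{Step 4: property \textup{(d)} and descent.} To prove (d) on $B_s(Y)$, we may assume by (c) that $X$ is integral of dimension $\leq s$. If $h=0$, both sides vanish. Otherwise $\dim X_0\leq s-1$. The universal chart of length $c_0$ then restricts over $X_0$ to the universal chart of $\pi_0$, for the indices $(s-1,w-p)$. The latter has weight $\leq w-p+pN$ by Proposition \ref{prop:key}. So we may apply $h^!$ to \eqref{eq:chart} and use the inductive case of (d) for $z$. This proves (d).

Applying (d) to $\pi\times\id_{\Aa^1}$ gives $\pi_!\circ(i_0^!-i_1^!)=0$ on $B_{s+1}(Y\times\Aa^1)$. By \eqref{eq:kernel}, the morphism $\pi_!$ factors through $\CK_s(Y)$. The induction is complete.

\emph{Step 5: arbitrary varieties.} Choose a torsor $X'\to X$ with $X'$ affine, and define $\pi_!$ so that it commutes with the pull-back to $X'$. It then commutes with the pull-back to any affine $X''$ smooth over $X$, as one checks on the affine torsor $X'\times_XX''$ over $X''$. Thus $\pi_!$ does not depend on $X'$, and the properties follow from the affine case.
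\end{proof}

\begin{lemma}\label{lem:product}
The morphisms $\pi_!$ are compatible with increasing $w$. Moreover, let $\pi'\colon Y'\to X'$ be a cover of $\Fp$-varieties of weight $\leq w'$. For $y\in\CK_s(Y)$ and $y'\in\CK_{s'}(Y')$ we have
\[
(\pi\times\pi')_!(y\times y')=\pi_!y\times\pi'_!y'\quad\text{in }R_{s+s',w+w'}(X\times_{\Fp}X').
\]
\end{lemma}
\begin{proof}
The left-hand side is defined by Lemma \ref{lem:weight}. In both statements, properties (b) and (c) allow us to restrict to the support of $y$, to pass to a torsor, and to push forward along a chart. We may thus assume that $\pi$ is a standard cover $\kappa$ as in (e), and that $y=\kappa^*x+\beta z$. When $ps\leq w$ we can arrange that $z=0$, using the standard cover of length zero. The first statement now follows from (e), (a) and induction on $ps-w$.

For the second, reduce likewise to $y'=\kappa'^*x'+\beta z'$. A product of standard covers is standard, so the formula holds for $\kappa^*x\times\kappa'^*x'$ by (e). It holds for the other three terms by (a) and induction on $\max(ps-w,0)+\max(ps'-w',0)$.
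\end{proof}

\section{Construction}
In this section $e<\infty$. Let $d\geq0$. When $\dim X\leq d$ we have a morphism $F_!\colon\G(X)\to R_{d,w_d}(X)$. Since $F_*$ multiplies $d$-cycles by $p^{d+e}$, Lemma \ref{lem:R} shows that
\begin{equation}\label{eq:delta}
F_!x=\sigma^{d+e}x+\Delta_d(x)
\end{equation}
for a unique $\Delta_d(x)\in R_{d-1,w_d}(X)$. The Frobenius of a closed subscheme $Z\subset X$ factors as $Z\to F^{-1}Z\to Z$. Hence $F_!$ and $\Delta_d$ commute with closed embeddings, by (b) and (c) of Proposition \ref{prop:divided}. They are therefore defined on $B_d(X)$ for any variety $X$.

\begin{lemma}\label{lem:delta}
The morphism $\Delta_d$ factors through $\CK_d(X)$, and commutes with projective push-forwards. For $d>0$ and $x\in\CK_{d-1}(X)$ we have
\begin{equation}\label{eq:deltabeta}
\Delta_d(\beta x)=\sigma^{d-1+e}x+\Delta_{d-1}(x)-\sigma^{d+e}x.
\end{equation}
\end{lemma}
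\begin{proof}
Let $\Gamma\subset X\times\Aa^1$ be an integral closed subscheme of dimension $\leq d+1$ which dominates $\Aa^1$, with fibres $\Gamma_0$ and $\Gamma_1$. By \eqref{eq:kernel}, the first statement amounts to the equality $\Delta_d[\Oc_{\Gamma_0}]=\Delta_d[\Oc_{\Gamma_1}]$ in $R_{d-1,w_d}(X)$.

Factor the Frobenius of $X\times_{\Fp}\Aa^1$ as $\phi\circ(F\times\id)$, where $\phi=\id\times F$ is a standard cover of length one. Put $\Gamma'=\phi^{-1}\Gamma$. This scheme is flat over $\Aa^1$, and its fibre over $a\in\{0,1\}$ is $\Gamma_a$. The map $F\times\id$ induces a cover $\pi\colon\Gamma\to\Gamma'$ with $\delta(\eta)\geq\dim\eta+e-1$ at each point. Thus $\pi$ has weight $\leq w_d+p$. Its fibre over $a$ is the Frobenius of $\Gamma_a$, which has weight $\leq w_d$. Consider
\[
\alpha=\pi_![\Oc_\Gamma]-\sigma^{d+e}[\Oc_{\Gamma'}]\in R_{d+1,w_d+p}(\Gamma').
\]
The element $\phi_*\varepsilon(\alpha)=F_*[\Oc_\Gamma]-p^{d+e+1}[\Oc_\Gamma]$ lies in $\G(\Gamma)_{(d)}$. As $\phi_*$ is injective on cycles, Lemma \ref{lem:R} shows that $\alpha\in R_{d,w_d+p}(\Gamma')$. By Proposition \ref{prop:divided}(d) we have $i_a^!\alpha=\Delta_d[\Oc_{\Gamma_a}]$ in $R_{d-1,w_d}(\Gamma_a)$. We conclude by pushing $\alpha$ forward to $X\times\Aa^1$, where $i_0^!=i_1^!$.

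By \eqref{eq:delta}, the morphism $F_!$ also factors through $\CK_d(X)$. It satisfies $F_!\circ\beta=F_!$, by Proposition \ref{prop:divided}(a) and Lemma \ref{lem:product}. In view of Lemma \ref{lem:R}, this gives \eqref{eq:deltabeta} when $\dim X<d$, and hence in general.

Let us show that $F_!$ commutes with the projection $X\times\Pp^N\to X$. It suffices to consider $x\times[\Oc_{\Pp^j}]$ with $x\in\CK_{d-j}(X)$, and we may assume that $N=j$ and $\dim X\leq d-j$. By Lemma \ref{lem:product},
\[
F_!(x\times[\Oc_{\Pp^j}])=F_!x\times F_![\Oc_{\Pp^j}].
\]
The group $R_{j,j}(\Spec\Fp)$ is generated by $\sigma^01$, where $1\in\CK_0(\Spec\Fp)$, and $\varepsilon$ identifies it with $\Zz$. Since $\chi(F_*\Oc_{\Pp^j})=1$, the push-forward of $F_![\Oc_{\Pp^j}]$ is this generator. So the displayed element pushes forward to $F_!x=F_!(\beta^jx)$, as required.

Thus $F_!$ commutes with all projective push-forwards. To deduce the same for $\Delta_d$, reduce to a morphism between varieties of dimension $\leq d$, and use the uniqueness in \eqref{eq:delta}.
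\end{proof}

\begin{theorem}\label{th:lift}
Assume that $e<\infty$. Fix $i\geq0$, and write $\lambda_d=\lambda(i+e,d-i)$ for $d\geq i$. There are morphisms
\[
\Theta_d\colon\CK_d(X)\to\CH_i(X)\otimes\Zz_{(p)}\qquad(d\geq i),
\]
commuting with projective push-forwards, such that:
\begin{enumerate}[(i)]
\item $\Theta_i$ is the canonical map;
\item $\Theta_d\circ\beta=p^{\lambda_d-\lambda_{d-1}}\cdot\Theta_{d-1}$ for $d>i$;
\item the image of $\Theta_d(x)$ in $\CH_i(X)_\Qq$ is $p^{\lambda_d}\cdot\ch_i(x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $r=i+e$. We define $\Theta_i$ by (i), and use induction on $d>i$. Define
\[
\Phi_d\colon R_{d-1,w_d}(X)\to\CH_i(X)\otimes\Zz_{(p)}
\]
on a generator $\sigma^cx$ with $x\in\CK_m(X)$ by
\[
\Phi_d(\sigma^cx)=p^{\lambda_d-\lambda_m+c-r}\cdot\Theta_m(x)\quad\text{if }m\geq i,
\]
and by zero if $m<i$. The exponent is non-negative by Lemma \ref{lem:lambda}. The relations are respected, by (ii) and because $\Theta_i\circ\beta=0$. Set
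\[
\Theta_d=(1-p^{d-i})^{-1}\cdot\Phi_d\circ\Delta_d.
\]
This commutes with projective push-forwards by Lemma \ref{lem:delta}.

For $x\in\CK_{d-1}(X)$ we have
\[
\Phi_d\Delta_{d-1}(x)=p^{\lambda_d-\lambda_{d-1}}(1-p^{d-1-i})\cdot\Theta_{d-1}(x).
\]
This follows from the definition of $\Theta_{d-1}$ if $d-1>i$, and both sides vanish if $d-1=i$. Applying $\Phi_d$ to \eqref{eq:deltabeta}, we find
\[
\Phi_d\Delta_d(\beta x)=p^{\lambda_d-\lambda_{d-1}}\big(p^{d-1-i}+(1-p^{d-1-i})-p^{d-i}\big)\cdot\Theta_{d-1}(x),
\]
which is (ii).

Rationally we have $\Phi_d=p^{\lambda_d-r}\cdot\ch_i\circ\,\varepsilon$, by induction. The image of $\varepsilon\Delta_d(x)$ in $\G(X)$ is $F_*x-p^{d+e}x$. So (iii) follows from Lemma \ref{lem:eigen}.
\end{proof}

\part{Applications}

\section{Chow groups and the topological filtration}
Consider the natural surjection $\varphi_i\colon\CH_i(X)\to\gr_i\G(X)$. When $X$ is smooth of pure dimension $d>i$, its kernel is killed by $(d-i-1)!$ \cite[Example 15.3.6]{Ful}. For arbitrary $X$, the kernel is studied in \cite[\S5]{HM} by means of Adams operations.

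\begin{proposition}
Assume that $e<\infty$, and let $X$ be a variety of dimension $d>i$. Then the $p$-primary part of $\ker\varphi_i$ is killed by $p^{\lambda(i+e,d-i-1)}$, an integer which is at most $(d-i)^{i+e}$.
\end{proposition}
\begin{proof}
Lift an element of $\ker\varphi_i$ to $x\in\CK_i(X)$. After subtracting an element of $\beta\CK_{i-1}(X)$, we may assume that $x$ maps to zero in $\G(X)$. As $\CK_{d-1}(X)$ is a subgroup of $\G(X)$, this means that $\beta^{d-1-i}x=0$. Theorem \ref{th:lift} gives
\[
p^{\lambda(i+e,d-i-1)}\cdot\Theta_i(x)=\Theta_{d-1}(\beta^{d-1-i}x)=0.
\]
The last assertion holds because each $p^{a_j}$ in the definition of $\lambda(r,n)$ is at most $n+1$.
\end{proof}

\section{Instability of Steenrod operations}
Since the conjecture holds, the construction of \cite[\S5]{Hau} applies for every $j\geq0$. It yields operations
\[
T_j\colon\CH_{i+j(p-1)}(X)\otimes\Zz/p\to(\CH_i(X)/\text{torsion})\otimes\Zz/p,\qquad[Z]\mapsto p^j\cdot\ch_i[\Oc_Z].
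\]
Their topological models are dual to the reduced powers $P^j$, which vanish on $H^{2i}$ when $j>i$. In characteristic $p$ this vanishing holds for algebraic cycles, with a shift by $e$.

\begin{proposition}
The operation $T_j$ with values in dimension $i$ vanishes when $j>i+e$. Over the fields of Theorem \ref{th:sharp}, it is non-zero on some variety when $j\leq i+e$.
\end{proposition}
\begin{proof}
We have $p^a-1\geq a(p-1)$, with equality only for $a\leq1$. Hence $\lambda(i+e,j(p-1))$ equals $j$ if $j\leq i+e$, and is smaller than $j$ otherwise. Now apply Theorems \ref{th:main} and \ref{th:sharp}.
\end{proof}

\end{document}
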